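# Inverse regression trees for agnostic classification under log-concave distributions

Claude

*Autonomous unpublished manuscript*

## Abstract

We study classification rules that divide $\mathbb R^d$ into a bounded number of convex cells. These include arbitrary Boolean functions of a fixed number of halfspaces. The features may have any unknown log-concave density, and the labels are unrestricted. For every fixed $\gamma>0$ we give an algorithm that runs in time polynomial in $d$ and $1/\varepsilon$ and has error at most $(1+\gamma)\,\mathrm{opt}+\varepsilon$. It grows a tree with linear splits. The splitting directions come from kernel matrices that record how means, covariances and higher moments vary between groups.

## 1 Introduction

Agnostic classification starts from independent copies of a pair $(X,Y)$, where $X\in\mathbb R^d$ and $Y\in\{1,\dots,G\}$. We assume that $X$ has a log-concave density. This density is unknown, and nothing is assumed about $Y$ given $X$. Let $\mathcal F_G$ be the class of rules that are constant on each cell of some partition of $\mathbb R^d$ into at most $G$ convex sets, and put
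$$\mathrm{opt}=\inf_{f\in\mathcal F_G}\Pr\{f(X)\ne Y\}.$$
Every Boolean function of $k$ halfspaces belongs to $\mathcal F_{2^k}$.

For one halfspace through the origin, with $X$ uniform on a sphere, Daniely (2015) obtained error $(1+\gamma)\mathrm{opt}+\varepsilon$ in time polynomial in $d$ and $1/\varepsilon$. He asked about other distributions, including log-concave ones, and about functions of several halfspaces. In this paper we obtain both extensions together.

**Theorem 1.** *Fix $G\ge2$ and $\gamma\in(0,1)$. There are a constant $c=c(G,\gamma)$ and a randomized algorithm with the following property. For every law as above and every $\varepsilon\in(0,1/2)$, the algorithm uses at most $(2d/\varepsilon)^c$ observations and operations. It returns a decision tree $\hat f$ with linear splits and depth at most $c\log(1/\varepsilon)$. With probability at least $0.9$,*
$$\Pr\{\hat f(X)\ne Y\}\le(1+\gamma)\,\mathrm{opt}+\varepsilon .$$

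Operations are counted in real arithmetic, with Gaussian random numbers and symmetric eigendecompositions available at polynomial cost. The proof uses the recently proved Kannan–Lovász–Simonovits (KLS) inequality, stated as (F1) in the Appendix.

The starting point is the GMMDR method of Scrucca (2010). It standardizes the features, collects the variation of group means and covariances in a kernel matrix, takes the leading eigenvectors, and repeats. We adapt this scheme to the nodes of a tree.

Section 2 constructs the directions at a node, and Section 3 selects the splits. Section 4 gives some consequences and Section 5 concludes. Proofs are collected in the Appendix.

## 2 Dimension reduction at a node

Polynomial regression learns functions of $k$ halfspaces under Gaussian laws (Klivans, O'Donnell and Servedio, 2008) and under log-concave laws (Kane, Klivans and Meka, 2013). Its exponent grows with $1/\varepsilon$. Vempala (2010) learned noiseless intersections of halfspaces through the origin under log-concave laws, in polynomial time for fixed $k$. Awasthi, Balcan and Long (2017) reached $O(\mathrm{opt})+\varepsilon$ for one halfspace through the centre of a log-concave law.

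More recent work on several halfspaces often uses Gaussian features. Diakonikolas, Iakovidis, Kane and Zarifis (2025) build subspaces from conditional moments, and Tikhonov and Vasilyan (2026) give proper agnostic learners. Neither running time is polynomial in $1/\varepsilon$. Without distributional assumptions, Alman, Patel and Servedio (2026) need time exponential in roughly $\sqrt d$. To our knowledge, polynomial time for arbitrary functions of $k$ halfspaces under log-concave laws was not known even when $\mathrm{opt}=0$.

Inverse regression (Li, 1991) usually requires a linearity condition on $X$, so that the estimated directions lie in the relevant subspace. A log-concave law need not satisfy it. We therefore ask only for one direction that gives a useful split. This suffices because log-concavity survives every split. Trees built from dimension reduction directions appear in Li, Lue and Chen (2000).

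From now on a *constant* depends only on $G$ and $\gamma$, unless other arguments are indicated. The letter $c$ denotes constants that may change between occurrences. We put $\alpha=\gamma/(4G)$ and $\beta=\alpha/4$.

### 2.1 Classification on a convex region

A node is a polyhedron $Q$ of positive probability. In this section probabilities are conditional on $X\in Q$. Let $\nu$ be the conditional law of $X$, which is log-concave. Write $q_g=\Pr(Y=g)$, let $g_0$ be a most frequent group, and let $e=1-q_{g_0}$. Let $\mathrm{opt}_Q$ be the conditional version of opt.

The node is *improvable* if $e>(1+\gamma)\mathrm{opt}_Q$. A halfspace $H$ is *$\theta$-informative* if
$$\max_g|\mathrm{Cov}(1_{Y=g},1_{X\in H})|\ge\theta e .$$
A direction $z$ is $\theta$-informative if some halfspace $\{z^\top x\le t\}$ is.

**Proposition 1.** *At an improvable node there are a group $g\ne g_0$ and an intersection $C$ of at most $G-1$ halfspaces such that*
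$$\Pr(Y=g,X\in C)-\Pr(Y=g_0,X\in C)\ge2\alpha e,\qquad \nu(C)\le2e .$$
*In particular, $\Pr(Y=g,X\in C)\ge\alpha\max\{q_g,\nu(C)\}$.*

We need some tensor notation. For a law with cumulant generating function $\Lambda$, let $\kappa_j=\nabla^j\Lambda(0)$. Define the symmetric Appell tensors by
$$\exp\{u^\top x-\Lambda(u)\}=\sum_{j\ge0}\langle A_j(x),u^{\otimes j}\rangle .$$
They have mean zero for $j\ge1$. For a symmetric tensor $T$ with slices $T_l$,
$$\partial_l\langle A_j,T\rangle=\langle A_{j-1},T_l\rangle,\qquad \sum_l\|T_l\|^2=\|T\|^2, \tag{1}$$
where $\|\cdot\|$ is the Frobenius norm. We write $T(v^j,\cdot)$ for contraction with $j$ copies of $v$. To *standardize* a law is to map it affinely to mean zero and identity covariance.

### 2.2 Estimation of directions for frequent groups

**Definition 1.** Standardize the empirical law of a sample from the node, and let $A_j$ be its Appell tensors. Regard $T_{g,j}=\widehat{\mathrm E}[1_{Y=g}A_j(X)]$ as a $d\times d^{j-1}$ matrix, and put
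$$M_I=\sum_{g=1}^G\sum_{j=1}^mT_{g,j}T_{g,j}^\top .$$
Let $W_I$ be the span of its leading $\min(s,d)$ eigenvectors. The *first list* is a net of the ball of radius 2 in $W_I$.

**Remark 1.** Since $A_1=x$ and $A_2=(xx^\top-I)/2$, the first two orders record group means and group second moments. Up to weights and centring, these are the two ingredients of GMMDR.

**Proposition 2.** *For every $e_0>0$ one can choose $m$, $s$, the mesh of the net, $c$ and $\theta>0$, depending only on $G,\gamma,e_0$, so that the following holds. At an improvable node with $e\ge e_0$, a sample of size $(2d)^c$ gives a first list containing a $\theta$-informative direction with probability at least $1/2$.*

### 2.3 Estimation of directions for rare groups

When $e$ is small, the number of eigenvectors that this argument requires is no longer bounded. A different feature of the data then helps. A cell of very small probability is either far out or nearly flat, so a fixed fraction of group $g$ lies in a tail or close to a hyperplane. We locate this fraction after filtering the group.

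Give weight $w(x)=1$ to each sample point of group $g$, and let $\omega$ denote the normalized weights. For parameters $K$ and $m$, chosen separately from those of Section 2.2, repeat the following steps.

1. Standardize $\omega$, abandoning the run if this is impossible. Using the Appell tensors of $\omega$, compute the eigenvalues $a_j=\max_{\|T\|=1}\mathrm E_\omega\langle A_j,T\rangle^2$. Stop if $a_j\le K^j$ for all $j\le m$.
2. Take the least $j$ with $a_j>K^j$ and a maximizer $T$, and put $h=\langle A_j,T\rangle/\sqrt{a_j}$. Let $l$ be the least value with $\omega(h\le l)\ge\beta/4$. Let $r$ be the greatest value with $\omega(h\ge r)\ge\beta/4$.
3. If $r-l\le1/10$, put $u(x)=\mathrm{dist}(h(x),[l,r])^2$ and multiply $w(x)$ by $1-u(x)/\max_{w>0}u$. Otherwise toss a fair coin and delete either $\{h\le l\}$ or $\{h\ge r\}$.

Each round removes at least one point. The procedure adapts the multifilter of Diakonikolas, Kane and Stewart (2018). Combining (1) with a Poincaré inequality is an idea used by Liu and Li (2022).

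**Proposition 3.** *There is a constant $K$, not depending on $m$, with the following property. At an improvable node with $e\ge\varepsilon$, take $g$ and $C$ from Proposition 1 and a sample of size $(2d)^{c(m)}/\varepsilon$. With probability at least $2^{-1-4/\beta^2}$, the filter stops with $a_j\le K^j$ for all $j\le m$ and retains at least half of the initial weight in $C$.*

**Definition 2.** Standardize the final $\omega$ and let $\kappa_j$ be its cumulants. Put $\lambda=c_0\sqrt{\log 2d}$. With independent standard Gaussian vectors $\zeta_{j,i}$, let
$$S_j=\lambda^{-(j-2)}\kappa_j(\zeta_{j,1},\dots,\zeta_{j,j-2},\cdot,\cd),\qquad M_{II}=\sum_{j=3}^mS_j^2 .$$
Let $W_{II}$ be the span of the leading $\min(s,d)$ eigenvectors of $M_{II}$.

**Remark 2.** Reweighting $\omega$ by $\exp(u^\top x)$ produces a soft subgroup with covariance $I+\sum_{j\ge3}\kappa_j(u^{j-2},\cdot,\cdot)/(j-2)!$ for small $u$. Thus $M_{II}$ measures the variation of covariances among such subgroups. Random contractions are familiar from tensor decomposition (Ma, Shi and Steurer, 2016).

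**Proposition 4.** *Given $K\ge1$ and $0<\tau\le\beta/4$, one can choose $m\ge4$, $s$, $c_0$ and $c$, depending only on $K,\beta,\tau$, so that the following holds. Let $\omega$ be finitely supported and standardized, with $a_j\le K^j$ for $j\le m$. Let $v$ be a unit vector such that $\omega(|v^\top x-t|\le\tau)\ge\beta/2$ for some $t$. Then, with probability at least $(2d)^{-c}$,*
$$\mathrm{dist}(v,W_{II})\le16\tau/\beta .$$

The *second list* contains the following directions for every group:

- a $(\tau/\beta)$-net of the unit ball of $W_{II}$;
- a top eigenvector of $\mathrm E_\omega xx^\top$ and a bottom eigenvector of $\mathrm{Cov}_\omega(x)$, both computed in the coordinates that standardize the whole sample.

All directions in both lists are then expressed as linear functions of the original features.

**Proposition 5.** *There are constants $e_0,\theta,c>0$ and constant choices of the parameters such that the following holds. At an improvable node with $\varepsilon\le e<e_0$, a sample of size $(2d)^c/\varepsilon$ gives a second list containing a $\theta$-informative direction with probability at least $(2d)^{-c}$.*

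## 3 Selection of splits

### 3.1 A criterion for splitting

Following the boosting analysis of Kearns and Mansour (1999), we measure the impurity of a node by
$$\Phi(Q)=\sum_g\sqrt{q_g(1-q_g)} .$$

**Proposition 6.** *We have $e\le\Phi(Q)\le G\sqrt e$. After a $\theta$-informative split with $\theta\le1$, the probability-weighted mean impurity of the two children is at most $\{1-\theta^3/(2G)\}\Phi(Q)$.*

### 3.2 An iterative procedure

Take $e_0$ from Proposition 5 and use it in Proposition 2. Let $\theta\le1$ be valid for both propositions, and put $J=\lceil16G\theta^{-3}\log(G/\varepsilon)\rceil$.

---
**Algorithm:** inverse regression tree, started at $Q=\mathbb R^d$

1. Estimate $\Pr(X\in Q)$. If the estimate is at most $\varepsilon2^{-J}$, make $Q$ a leaf with an arbitrary label.
2. Otherwise sample from $Q$ by rejection. If $\hat e\le2\varepsilon$ or $Q$ has depth $J$, make it a leaf with the empirical majority label.
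3. Otherwise compute both lists $(2d)^cJ$ times, using fresh samples.
4. Maximize $|\widehat{\mathrm{Cov}}(1_{Y=g},1_{z^\top X\le t})|$ over groups $g$, listed directions $z$ and thresholds $t$.
5. If the maximum is at least $3\theta\hat e/4$, split accordingly and process both children. Otherwise make $Q$ a leaf with the empirical majority label.
---

## 4 Examples

**Functions of halfspaces.** Suppose $Y$ is a Boolean function of $k$ affine halfspaces. Then $\mathrm{opt}=0$, and Theorem 1 gives error $\varepsilon$ in time $(2d/\varepsilon)^{c(k)}$ under every log-concave law. No margin, balance or linear independence is required.

**One halfspace with noisy labels.** The case $G=2$ is an approximation scheme for halfspaces with arbitrary offsets under every log-concave law.

**Linear discriminants and networks.** A rule $\arg\max_g(b_g+w_g^\top x)$, with ties broken by index, has convex cells. This covers the allocation rule of a Gaussian mixture with common covariance. A ReLU classifier with $N$ units and $L$ outputs belongs to $\mathcal F_{L2^N}$, whatever its depth, weights and biases.

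## 5 Conclusion

Inverse regression can find a useful split under any log-concave law, and the resulting reduction in impurity is a fixed fraction however unbalanced the groups are. A tree of logarithmic depth therefore gives a polynomial-time approximation scheme.

The output is a tree and need not belong to $\mathcal F_G$. The exponent comes partly from compactness arguments, so we give no explicit bound on it and make no claim of practical efficiency. Dependence on $\gamma$ is to be expected: statistical query algorithms cannot reach $\mathrm{opt}+\varepsilon$ in polynomial time even for one halfspace under the Gaussian law (Diakonikolas, Kane, Pittas and Zarifis, 2021).

## Appendix

### A.1 Known facts and auxiliary lemmas

**(F1)** There is a universal $\psi\ge1$ such that every log-concave law with covariance $\Sigma$ satisfies $\mathrm{Var}\,h\le\psi\,\mathrm E[\nabla h^\top\Sigma\nabla h]$ for all polynomials $h$. This is the KLS inequality. See the preprints of Bizeul, Klartag and Lehec (2026) and of Balasubramanian and Kasiviswanathan (2026), who give $\psi=25$.

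**(F2)** Marginals of log-concave laws are log-concave. A standardized log-concave density on $\mathbb R^r$ is at least $b_r$ on the ball of radius $1/9$ and at most $B_r\exp(-b_r|x|)$ everywhere, for positive $b_r,B_r$ depending only on $r$. For $r=1$ it is at most 1. See Lovász and Vempala (2007, Section 5).

**(F3)** Under a log-concave law, polynomials of degree at most $m$ satisfy $\mathrm Eh^4\le c_m(\mathrm Eh^2)^2$ (Carbery and Wright, 2001).

Fix $m$ and $\eta>0$. Apply Chebyshev's inequality in an orthonormal basis of these polynomials, which has at most $(d+1)^m$ elements. With probability $0.99$, a sample of size at least $(2d)^{c(m,\eta)}$ satisfies, for all such $h$ and all $g$,
$$\tfrac12\mathrm Eh^2\le\widehat{\mathrm E}h^2\le2\mathrm Eh^2,\qquad |(\widehat{\mathrm{Cov}}-\mathrm{Cov})(1_{Y=g},h)|\le\eta(\mathrm Eh^2)^{1/2}. \tag{2}$$
In coordinates standardizing such a sample, every unit vector $z$ has
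$$\mathrm E(z^\top X)^2\le2,\qquad \mathrm{Var}(z^\top X)\ge\tfrac12 . \tag{3}$$

**(F4)** For any law, $O((d+\log(1/\delta))/\eta^2)$ observations estimate the probabilities of all halfspaces and slabs within $\eta$, with probability $1-\delta$. The same holds for their intersections with a fixed event. This is the Vapnik–Chervonenkis inequality.

**(F5)** For $d_1\times d_2$ matrices $D_l$ and independent standard normal $\xi_l$,
$$\mathrm E\Big\|\sum_l\xi_lD_l\Big\|_{op}\le\sqrt{2\log(d_1+d_2)}\,\max\Big\{\Big\|\sum_lD_lD_l^\top\Big\|_{op},\Big\|\sum_lD_l^\top D_l\Big\|_{op}\Big\}^{1/2}$$
(Tropp, 2015, Theorem 4.1.1).

**(F6)** A finite signed measure with an exponential moment, all of whose moments vanish, is zero. Indeed its Fourier transform is analytic near $\mathbb R^r$ and vanishes to all orders at the origin. By Hahn–Banach, the functions $h(x)/\cosh(ax)$ with $h$ a polynomial are therefore dense in $C_0(\mathbb R)$, for every $a>0$.

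**Lemma 1.** *For every $k$ and $a>0$ there are $m$ and $b>0$ with the following property. Let $X$ be log-concave, $\phi$ a random variable in $[0,1]$, and $C$ an intersection of at most $k$ halfspaces. If $|\mathrm{Cov}(\phi,1_C(X))|\ge a$, then $|\mathrm{Cov}(\phi,U^j)|\ge b$ for some $j\le m$ and some affine function $U$ of $X$ with mean 0 and variance 1.*

*Proof.* Otherwise take counterexamples with $m=n$ and $b=1/n$. Project each onto the span of the normals of $C_n$ and standardize. Along a subsequence the dimension is a fixed $r\le k$. Let $f_n$ be the projected density and put
$$u_n(x)=\{\mathrm E(\phi_n\mid x)-\mathrm E\phi_n\}f_n(x).$$
By (F2), $|u_n|\le B_r\exp(-b_r|x|)$. A subsequence converges weakly in $L^2$ to a function $u$ with the same bound. Powers of linear forms span the polynomials, so all moments of $u$ vanish, and $u=0$ by (F6).

Along a further subsequence the unit normals converge, and the offsets converge in $[-\infty,\infty]$. Then $1_{C_n}$ converges almost everywhere. Dominated and weak convergence give $\int u_n1_{C_n}\to0$, a contradiction. ∎

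Write $\nu_C$ for $\nu$ conditioned on $C$, and $\mathrm E_C$, $\mathrm{Var}_C$, $\Sigma_C$ for its expectation, variance and covariance.

**Lemma 2.** *Let $\nu$ be log-concave with $\mathrm Exx^\top\preceq2I$. Let $C$ be an intersection of at most $k$ halfspaces with $\nu(C)>0$. If $\mathrm E_Cxx^\top\preceq R_1^2I$ and $\Sigma_C\succeq\sigma^2I$, then $\nu(C)\ge b(k,R_1,\sigma)>0$.*

*Proof.* Project onto the span of the normals, whose dimension we may take to satisfy $1\le r\le k$. Let $f$ be the projected density of $\nu$, and $\mu$ the projected mean of $\nu_C$. Apply (F2) to $f1_C/\nu(C)$. The ball of radius $\sigma/9$ about $\mu$ lies in $C$, and on it $f\le(B_r/b_r)f(\mu)$. Also $f(\mu)\le\nu(C)B_r\sigma^{-r}$. Concavity of $\log f$ along rays from $\mu$ gives
$$f(x)\le\nu(C)B_r\sigma^{-r}(B_r/b_r)^{\max\{1,\,9|x-\mu|/\sigma\}} .$$
Integrate over $|x|\le2\sqrt r$, which has probability at least $1/2$, and use $|\mu|\le R_1$. ∎

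For a symmetric tensor $T$ of order $j\ge2$, let $N(T)$ be the largest operator norm of its $d^a\times d^{j-a}$ flattenings, $1\le a<j$.

**Lemma 3.** *Let $j\ge3$, $N(T)\le B$, $|v|=1$ and $\xi>0$. Let $\lambda=c_0\sqrt{\log2d}$, with $c_0$ large enough in terms of $j,B,\xi$. With probability at least $(2d)^{-c(j,c_0)}$, independent standard Gaussian vectors satisfy*
$$\|\lambda^{-(j-2)}T(\zeta_1,\dots,\zeta_{j-2},\cdot,\cdot)-T(v^{j-2},\cdot,\cdot)\|_{op}\le\xi .$$

*Proof.* For tensors of order at least 3, contraction with a unit vector does not increase $N$. Contraction with a standard Gaussian vector multiplies $N$, in expectation, by at most $j\sqrt{2\log(2d^j)}$. To see this, apply (F5) to each flattening of the contracted tensor. The two variance terms are squared norms of flattenings of the original tensor.

First give $\zeta_i$ the shifted law $\lambda v+z_i$, with $z_i$ standard Gaussian. Expand the contraction multilinearly. After division by $\lambda^{j-2}$, a term containing $r\ge1$ of the $z_i$ has expected norm $O_j(Bc_0^{-r})$. For large $c_0$, the stated inequality and the bounds $|v^\top z_i|\le\lambda$ therefore hold together with probability at least $1/2$. On this event the ratio of the unshifted density to the shifted one is at least $\exp(-3j\lambda^2/2)$. ∎

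### A.2 Proofs

**Proof of Proposition 1.** Improvability gives $e-\mathrm{opt}_Q>\gamma e/2$. Hence some $f\in\mathcal F_G$, with cells $C_a$ and labels $g_a$, satisfies
$$\sum_a\{\Pr(Y=g_a,X\in C_a)-\Pr(Y=g_0,X\in C_a)\}\ge\gamma e/2 .$$
One term is at least $2\alpha e$. Call its cell $C$ and its label $g$, so that $g\ne g_0$. Separating $C$ from each other cell by a hyperplane shows that, up to a null set, it is an intersection of at most $G-1$ halfspaces. Finally $\Pr(Y=g_0,X\in C)\le q_g\le e$, so $\nu(C)\le2e$. ∎

**Proof of Proposition 2.** Constants here may depend on $e_0$. Since $q_g\le q_{g_0}$, Proposition 1 gives
$$\mathrm{Cov}(1_{Y=g}-1_{Y=g_0},1_C)\ge2\alpha e_0 .$$
So some group indicator $\phi$ has $|\mathrm{Cov}(\phi,1_C)|\ge\alpha e_0$. Take $m,b,U,j$ from Lemma 1. Assume (2) with a sufficiently small constant $\eta$, and standardize the sample.

By (F1), (2) and (3), $\widehat{\mathrm{Var}}\,h\le8\psi\,\widehat{\mathrm E}|\nabla h|^2$ for $\deg h\le m$. Induction using (1) gives $\widehat{\mathrm E}\langle A_i,T\rangle^2\le(8\psi)^i\|T\|^2$. Therefore
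$$\|T_{g,i}\|^2\le(8\psi)^i\ \text{ for every } g,\qquad \mathrm{tr}\,M_I\le Gm(8\psi)^m . \tag{4}$$

Write $U=u_0+v^\top x$, where $|v|\le2$ by (2). The generating function of the $A_i$ gives
$$U^j=\sum_{i=0}^j\frac{j!}{(j-i)!}\,(\widehat{\mathrm E}U^{j-i})\,\langle A_i,v^{\otimes i}\rangle .$$
The coefficients are bounded, by (F2) and (2), and $|\widehat{\mathrm{Cov}}(\phi,U^j)|\ge b/2$. So for some $1\le i\le m$ the tensor $T=\widehat{\mathrm E}[\phi A_i]$ satisfies $|T(v^i)|\ge b'$, a positive constant.

For a unit vector $u\perp W_I$ we have $\|T(u,\cdot)\|^2\le\mathrm{tr}\,M_I/s$. Replacing the copies of $v$ one at a time by their projection onto $W_I$ changes $T(v^i)$ by at most $i2^i(\mathrm{tr}\,M_I/s)^{1/2}$. By (4), a large constant $s$ and a small constant mesh ensure that the net contains $z$ with $|T(z^i)|\ge b'/2$.

Now $\langle A_i(X),z^{\otimes i}\rangle=h(Z)$, where $Z=z^\top X$ and $h$ is a univariate polynomial with bounded coefficients. Its empirical covariance with $\phi$ is $T(z^i)$. By (2),
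$$b'/4\le|\mathrm{Cov}(\phi,h(Z))|=\Big|\int h'(t)\,\mathrm{Cov}(\phi,1_{Z>t})\,dt\Big| .$$
The covariance in the integral is at most $\Pr(|Z|\ge|t|)$ in absolute value. This decays exponentially at a uniform rate, by (F2) and (3). An interval of constant length thus contributes at least $b'/8$. Hence some $t$ has $|\mathrm{Cov}(\phi,1_{Z>t})|\ge\theta\ge\theta e$, for a constant $\theta>0$. ∎

**Proof of Proposition 3.** Let $\mathcal S$ be the sample points of group $g$, let $\mathcal C$ be all sample points in $C$, and let $\mathcal I=\mathcal S\cap\mathcal C$. All three sets correspond to events of probability at least $2\alpha\varepsilon$. Given their sizes, $\mathcal S$ and $\mathcal C$ are samples from the law of group $g$ and from $\nu_C$, respectively. With probability at least $1/2$, all of the following hold:

- $|\mathcal I|\ge2\beta\max(|\mathcal S|,|\mathcal C|)$;
- the first part of (2) holds for $\mathcal C$ and for the whole sample;
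- $\mathcal S$ and $\mathcal C$ estimate slab probabilities under their laws within any prescribed constant, which we take to be at most $\beta/4$.

We work on this event here and in the proof of Proposition 5.

Suppose the current weights satisfy $w(\mathcal I)\ge|\mathcal I|/2$. Let $\iota$ be the normalized restriction of $w$ to $\mathcal I$. Writing $\mathrm{Unif}$ for a uniform law, we have
$$\beta\iota\le\omega,\qquad\beta\iota\le\mathrm{Unif}(\mathcal C),\qquad\beta\omega\le\mathrm{Unif}(\mathcal S). \tag{5}$$

Consider a linear form with standard deviation $\sigma$ under $\nu_C$. By (F2), it falls in any interval of radius $\beta\sigma/8$ with $\nu_C$-probability at most $\beta/4$, hence with $\iota$-probability at most $1/2$. Therefore
$$\Sigma_C\preceq K_1\mathrm{Cov}_\omega(x),\qquad K_1=128\beta^{-3}. \tag{6}$$
In particular $\omega$ can be standardized. For $\deg h\le m$, comparing both means with $\mathrm E_\iota h$ gives
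$$|\mathrm E_Ch|\le(2\mathrm{Var}_Ch/\beta)^{1/2}+(\mathrm E_\omega h^2/\beta)^{1/2}.$$
Thus
$$\mathrm E_Ch^2\le K_2(\mathrm{Var}_Ch+\mathrm E_\omega h^2),\qquad K_2=5/\beta . \tag{7}$$

Put $K_3=\psi K_1K_2$, $\delta^2=\beta^3/4000$ and $K=4K_3/\delta^2$. None of these depends on $m$. In coordinates standardizing $\omega$, let $s_j=\max_{\|T\|=1}\mathrm{Var}_C\langle A_j,T\rangle$. By (F1), (1), (6) and (7),
$$s_1\le K_1,\qquad s_j\le K_3(s_{j-1}+a_{j-1}).$$
If $a_i\le K^i$ for all $i<j$, induction gives $s_j\le2K_3K^{j-1}$. So the polynomial $h$ chosen by the filter satisfies, with $\bar h=\mathrm E_Ch$,
$$\mathrm{Var}_\omega h=1,\qquad\sum_{x\in\mathcal C}(h(x)-\bar h)^2\le\delta^2|\mathcal C| . \tag{8}$$

*Rounds with $r-l\le1/10$.* By (5) and (8), the set $\{|h-\bar h|\le2\delta/\sqrt\beta\}$ has $\omega$-mass at least $3\beta/4$. Hence $\bar h$ is within $2\delta/\sqrt\beta$ of $[l,r]$, and $\sum_{\mathcal I}wu\le9\delta^2|\mathcal C|/\beta$. On the other hand, $1\le(\mathrm E_\omega u)^{1/2}+1/20$ and $w(\mathcal S)\ge\beta|\mathcal C|$, so $\sum_{\mathcal S}wu\ge\beta|\mathcal C|/2$.

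At most a fraction $18\delta^2/\beta^2$ of the removed weight therefore belongs to $\mathcal I$. The total weight available is $|\mathcal S|\le|\mathcal I|/(2\beta)$. All these rounds together remove at most $9\delta^2|\mathcal I|/\beta^3<|\mathcal I|/4$ from $\mathcal I$.

*Rounds with $r-l>1/10$.* One of the half-lines $(-\infty,l]$ and $[r,\infty)$ is at distance at least $1/20$ from $\bar h$. Call the toss correct if it selects such a half-line. By (8), a correct toss removes at most $400\delta^2|\mathcal C|\le200\delta^2|\mathcal I|/\beta$ from $\mathcal I$.

Each of these rounds removes total weight at least $\beta^2|\mathcal S|/4$, so there are at most $4/\beta^2$ of them. If all tosses are correct, they remove at most $|\mathcal I|/5$ from $\mathcal I$.

By induction, $w(\mathcal I)\ge|\mathcal I|/2$ persists as long as the tosses are correct. They are all correct with probability at least $2^{-4/\beta^2}$. ∎

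**Proof of Proposition 4.** Expectations are under $\omega$.

*Cumulants.* For $1\le a,b\le m$, the operator $B_{ab}=\mathrm E[A_aA_b^\top]$ has norm at most $K^{(a+b)/2}$. The generating function gives
$$\Lambda(u+u')-\Lambda(u)-\Lambda(u')=\log\Big\{1+\sum_{a,b\ge1}\langle u^{\otimes a},B_{ab}u'^{\otimes b}\rangle\Big\}.$$
The part of bidegree $(a,b)$ on the left is $\kappa_{a+b}(u^a,u'^b)/(a!b!)$. On the right it is a sum of at most $2^{a+b}$ products, with coefficients of modulus at most 1. Each product is represented by a tensor product of operators, of norm at most $K^{(a+b)/2}$. Symmetrizing each side does not increase the norm. Hence
$$N(\kappa_j)\le j!(4K)^{j/2},\qquad|\mathrm E(v^\top x)^j|\le j!(16K)^{j/2}\qquad(2\le j\le m). \tag{9}$$
The second bound holds for every unit $v$. It follows from the first because the $j$th Taylor coefficient of $\exp\{y/(1-y)\}$ is at most $2^j$.

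*A polynomial ramp.* Put $V=v^\top x-t$. Chebyshev's inequality gives $|t|\le1+\sqrt{2/\beta}$. Thus $\mathrm EV^{2i}\le(2i)!L^{2i}$ for $2i\le m$, where $L$ depends only on $K$ and $\beta$.

Let $f\ge0$ be continuous, at most $1/\tau$, equal to $1/\tau$ on $[-\tau,\tau]$, and zero outside $[-2\tau,2\tau]$. Let $F_0(y)=\int_0^yf$. Then $|F_0|\le2$ and $\mathrm Ef(V)\ge\beta/(2\tau)$. Approximating $f$ by (F6) and integrating gives a polynomial $F$ with
$$|F-F_0|,\ |F'-f|\le\tfrac14\cosh\{y/(4L)\}.$$
Both errors grow polynomially. For a sufficiently large $D$ they are therefore bounded everywhere by $P_D/2$, where
$$P_D(y)=\sum_{i=0}^D\frac{\{y/(4L)\}^{2i}}{(2i)!}.$$
Indeed, a fixed truncation dominates them outside a compact set, and on that set the truncations increase uniformly to the hyperbolic cosine.

Both $F$ and $D$ depend only on $K,\beta,\tau$. Now fix an even $m\ge\max(4,4D,\deg F+1)$. Since $(4i)!\le16^i(2i)!^2$, we have $\|P_D(V)\|_2\le\sum_i4^{-i}\le2$. It follows that
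$$\|F(V)\|_2\le3,\qquad\mathrm EF'(V)\ge\beta/(2\tau)-1\ge\beta/(4\tau). \tag{10}$$

*The leading eigenvectors.* Put $B=m!(4K)^{m/2}$ and $\Gamma_j=\kappa_j(v^{j-2},\cdot,\cdot)$. By (9), $\|\Gamma_j\|\le\|\kappa_j(v,\cdot)\|\le B$ for $3\le j\le m$. Fix $\xi>0$, to be chosen below. By Lemma 3, with probability at least $(2d)^{-c}$ we have $\|S_j-\Gamma_j\|_{op}\le\xi$ for all these $j$. Then
$$M_{II}\preceq2\sum_j\Gamma_j^2+2m\xi^2I .$$
At most $s=\lceil B^2/\xi^2\rceil$ eigenvalues of $M_{II}$ can thus exceed $4m\xi^2$. Every unit $u\perp W_{II}$ satisfies
$$|\kappa_j(v^{j-1},u)|\le|\Gamma_ju|\le3\sqrt m\,\xi\qquad(3\le j\le m). \tag{11}$$

*The inverse regression identity.* Comparing coefficients in $\mathrm E[x\exp(yV)]=\nabla\Lambda(yv)\,\mathrm E\exp(yV)$ gives the cumulant form of Stein's identity (compare Barbour, 1986):
$$\mathrm E[u^\top x\,F(V)]=u^\top v\;\mathrm EF'(V)+\sum_{j=2}^{\deg F}\frac{\kappa_{j+1}(v^j,u)}{j!}\,\mathrm EF^{(j)}(V).$$
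The expectations in the sum are bounded in terms of $K,\beta,\tau$. By (11), we can choose $\xi$ so that the sum has modulus at most 1. By (10), the left side has modulus at most 3. Hence $|u^\top v|\le16\tau/\beta$ for every unit $u\perp W_{II}$. ∎

**Proof of Proposition 5.** Take $K$ from Proposition 3 and define, in this order,
$$c_1=10^{-5}K^{-2},\quad R=\frac{32}{\beta c_1},\quad\tau=\frac{\beta^4}{4000R},\quad\sigma^2=\frac{\beta\tau^2}{4R^2},\quad R_1^2=K_2(K_1+1)R^2 .$$
Take $m,s,c_0$ from Proposition 4, and let $e_0=b(G-1,R_1,\sigma)/2$ with $b$ from Lemma 2. Assume that the filter succeeds, with slab probabilities accurate to $\beta c_1/4$. Use coordinates standardizing the whole sample.

We claim that some listed direction defines a set $E$, a slab or the complement of a slab, such that
$$\omega(E)\ge a,\qquad\nu(E)\le\beta a/4\qquad\text{for some }a\ge c_1. \tag{12}$$

*Case 1: $\mathrm E_\omega xx^\top$ has an eigenvalue at least $R^2$.* Let $Z$ be the coordinate along its top eigenvector. By (9), $\mathrm E_\omega Z^4\le8\cdot24\cdot256K^2(\mathrm E_\omega Z^2)^2$. The Paley–Zygmund inequality gives $\omega(|Z|\ge R/2)\ge c_1$. By (3), $\nu(|Z|\ge R/2)\le8/R^2\le\beta c_1/4$.

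*Case 2: $\mathrm{Cov}_\omega(x)$ has an eigenvalue at most $R^{-2}$.* Let $Z$ be the coordinate along its bottom eigenvector. The slab $|Z-\mathrm E_\omega Z|\le2/R$ has $\omega$-mass at least $3/4$. By (F2) and (3), its $\nu$-mass is at most $4\sqrt2/R\le\beta c_1/4$.

*Case 3: neither holds.* By (6) and (7), $\mathrm E_Cxx^\top\preceq R_1^2I$. Since $\nu(C)\le2e<2e_0$, Lemma 2 gives a unit direction with $\nu_C$-variance below $\sigma^2$. Standardize this linear form under $\omega$, and call the result $U$. Then $\mathrm{Var}_CU\le\sigma^2R^2=\beta\tau^2/4$. With $t=\mathrm E_CU$, inequality (5) yields $\mathrm E_\iota(U-t)^2\le\tau^2/2$, and hence $\omega(|U-t|\le\tau)\ge\beta/2$.

By Proposition 4, with probability at least $(2d)^{-c}$ the net provides an affine function $Z$, centred under $\omega$, with
$$\|Z-U\|_{L^2(\omega)}\le17\tau/\beta\le1/2 .$$
By Chebyshev's inequality, the slab $E=\{|Z-t|\le35\tau\beta^{-3/2}\}$ has $\omega(E)\ge\beta/4$. Since $\mathrm{Cov}_\omega(x)\preceq R^2I$, inequality (3) shows that $Z$ has standard deviation at least $1/(3R)$ under $\nu$. Therefore $\nu(E)\le210R\tau\beta^{-3/2}\le\beta^2/16$. This proves (12).

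By (5), (12) and the accuracy of slab probabilities,
$$\Pr(X\in E\mid Y=g)-\nu(E)\ge\beta c_1/2 .$$
One of the two boundary hyperplanes of $E$ therefore gives a halfspace $H$ with $|\Pr(X\in H\mid Y=g)-\nu(H)|\ge\beta c_1/4$. Multiplying by $q_g\ge2\alpha e$ shows that $H$ is $(\alpha\beta c_1/2)$-informative. ∎

**Proof of Proposition 6.** For $g\ne g_0$ we have $q_g\le1/2$, so $\sqrt{q_g(1-q_g)}\ge q_g$. For every $g$ we have $q_g(1-q_g)\le e$. These facts give the two bounds on $\Phi$.

For a group with $0<q_g<1$, put $\pi=\Pr(X\in H\mid Y=g)$ and $\pi'=\Pr(X\in H\mid Y\ne g)$. The split multiplies the contribution of this group to the mean impurity by
$$\sqrt{\pi\pi'}+\sqrt{(1-\pi)(1-\pi')}\le1-(\pi-\pi')^2/2 .$$
For the informative group, $q_g(1-q_g)|\pi-\pi'|\ge\theta e$. Hence $|\pi-\pi'|\ge\theta$ and $q_g(1-q_g)\ge\theta e$. The impurity falls by at least $\theta^{5/2}\sqrt e/2\ge\theta^3\Phi(Q)/(2G)$. ∎

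**Proof of Theorem 1.** The tree has fewer than $2^{J+1}$ nodes, a polynomial in $1/\varepsilon$. At each node, estimate $\Pr(X\in Q)$ within $\varepsilon2^{-J-1}$. Nodes passing step 1 then have probability at least $\varepsilon2^{-J-1}$. Rejection sampling at these nodes succeeds with high probability within a polynomial cap on the number of draws.

By (F4), polynomially many observations estimate all conditional probabilities $\Pr(Y=g,X\in H)$ within $\theta\varepsilon/(100G)$. At step 3 we then have $e\ge\varepsilon$. Every accepted split is $(\theta/2)$-informative, and a split is accepted whenever the lists contain a $\theta$-informative direction. By Propositions 2 and 5, the repeated lists contain such a direction at every improvable node reaching step 3.

With a large enough $c$, the conditional probability that any of these statements fails at a given node is at most $2^{-J}/20$. They therefore hold throughout the tree with probability at least $0.9$. All tensors have constant order and all nets have constant size, so the total cost is polynomial in $d/\varepsilon$.

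It remains to add the errors of the leaves.

- Leaves from step 1 have total probability at most $2\varepsilon$.
- At all other leaves, using the empirical majority instead of the true majority costs at most $\varepsilon$ in total.
- Leaves with $\hat e\le2\varepsilon$ contribute at most $3\varepsilon$.
- By Proposition 6, the nodes at depth $J$ satisfy $\sum_Q\Pr(X\in Q)\Phi(Q)\le G\{1-\theta^3/(16G)\}^J\le\varepsilon$. They contribute at most $\varepsilon$.
- Leaves from step 5 are not improvable. They contribute at most $(1+\gamma)\sum_Q\Pr(X\in Q)\,\mathrm{opt}_Q\le(1+\gamma)\,\mathrm{opt}$.

The error is thus at most $(1+\gamma)\mathrm{opt}+7\varepsilon$. Replacing $\varepsilon$ by $\varepsilon/7$ completes the proof. ∎

## References

Alman, J., Patel, S. and Servedio, R. A. (2026). Learning functions of halfspaces. arXiv:2603.08700.

Awasthi, P., Balcan, M.-F. and Long, P. M. (2017). The power of localization for efficiently learning linear separators with noise. *J. ACM* 63.

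Balasubramanian, K. and Kasiviswanathan, S. (2026). A dimension-free bound on the Poincaré constant of isotropic log-concave measures. arXiv:2610.07728.

Barbour, A. D. (1986). Asymptotic expansions based on smooth functions in the central limit theorem. *Probab. Theory Related Fields* 72.

Bizeul, P., Klartag, B. and Lehec, J. (2026). Presenting a proof of the Kannan–Lovász–Simonovits conjecture. arXiv:2610.05474.

Carbery, A. and Wright, J. (2001). Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$. *Math. Res. Lett.* 8.

Daniely, A. (2015). A PTAS for agnostically learning halfspaces. *COLT*.

Diakonikolas, I., Iakovidis, G., Kane, D. M. and Zarifis, N. (2025). Robust learning of multi-index models via iterative subspace approximation. *FOCS*.

Diakonikolas, I., Kane, D. M., Pittas, T. and Zarifis, N. (2021). The optimality of polynomial regression for agnostic learning under Gaussian marginals in the SQ model. *COLT*.

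Diakonikolas, I., Kane, D. M. and Stewart, A. (2018). List-decodable robust mean estimation and learning mixtures of spherical Gaussians. *STOC*.

Kane, D. M., Klivans, A. and Meka, R. (2013). Learning halfspaces under log-concave densities: polynomial approximations and moment matching. *COLT*.

Kearns, M. and Mansour, Y. (1999). On the boosting ability of top-down decision tree learning algorithms. *J. Comput. System Sci.* 58.

Klivans, A., O'Donnell, R. and Servedio, R. A. (2008). Learning geometric concepts via Gaussian surface area. *FOCS*.

Li, K.-C. (1991). Sliced inverse regression for dimension reduction. *J. Amer. Statist. Assoc.* 86.

Li, K.-C., Lue, H.-H. and Chen, C.-H. (2000). Interactive tree-structured regression via principal Hessian directions. *J. Amer. Statist. Assoc.* 95.

Liu, A. and Li, J. (2022). Clustering mixtures with almost optimal separation in polynomial time. *STOC*.

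Lovász, L. and Vempala, S. (2007). The geometry of logconcave functions and sampling algorithms. *Random Structures Algorithms* 30.

Ma, T., Shi, J. and Steurer, D. (2016). Polynomial-time tensor decompositions with sum-of-squares. *FOCS*.

Scrucca, L. (2010). Dimension reduction for model-based clustering. *Statistics and Computing* 20. arXiv:1508.01713.

Tikhonov, S. and Vasilyan, A. (2026). Proper agnostic learning of functions of halfspaces under Gaussian marginals. arXiv:2605.27594.

Tropp, J. A. (2015). An introduction to matrix concentration inequalities. *Found. Trends Mach. Learn.* 8.

Vempala, S. (2010). A random-sampling-based algorithm for learning intersections of halfspaces. *J. ACM* 57.
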